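# Global transonic flow through a de Laval nozzle: balance laws without the non-resonance condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The global BV theory of nozzle flow assumes that no characteristic speed vanishes, which excludes transonic flow. We remove this assumption for general $n\times n$ systems, including the full Euler equations, in slowly varying nozzles with a nondegenerate throat. All BV data of the natural transonic size generate a unique global solution with uniformly bounded variation. If the nozzle has no straight part, the solution converges there to a steady flow. No stability or sign condition is imposed on the transonic shocks.

## 1. Introduction

Flow in a duct of cross section $e^{a(x)}$ is governed by a system
$$u_t+f(u)_x=a'(x)G(u),\qquad u(0,\cdot)=u_0. \tag{1.1}$$
When all characteristic speeds are bounded away from zero, Liu [L1] constructed global BV solutions and Amadori, Gosse and Guerra [AGG] proved well-posedness. Guerra, Marcellini and Schleper [GMS] extended this to unbounded integrable sources and passed to the limit of a discontinuous section. This non-resonance condition fails precisely when a nozzle takes the gas through the speed of sound.

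The best previous results at resonance are the following.

- Global existence is known for scalar equations [L3, IT, HT], and the Riemann problem for systems is solved in [GL].
- For isentropic gas, compensated compactness gives global solutions [T, CS], without BV bounds or uniqueness.
- Flows with a single transonic shock are treated in [L2, Li, HY, RXX]. Standing shocks are stable in an expanding duct and unstable in a contracting one.
- A global result for the Euler equations is given in [CHHQ] under a sign condition which, without friction and heating, forces the duct to expand everywhere.
- Ohnawa and Suzuki [OS] recently proved that steady barotropic transonic flows in a finite nozzle are stable under small, piecewise $H^2$ perturbations.

None of these covers general transonic data for the full Euler equations in a converging–diverging nozzle. We assume:

**(H1)** $f,G$ are smooth near $0\in\mathbb R^n$, $n\ge2$. The system is strictly hyperbolic, and each field is genuinely nonlinear (normalized by $\nabla\lambda_i\cdot r_i=1$) or linearly degenerate.

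**(H2)** $\lambda_k(0)=0$ for a genuinely nonlinear field $k$. With $l_i$ the basis dual to $r_i$ and $\ell=l_k(0)$,
$$\ell\, G(0)>0,\qquad c_*:=\ell\, DG(0)\,r_k(0)\neq0 .$$

**(H3)** $a=\varepsilon^2\alpha$. The function $\alpha\in C^2(\mathbb R)$ has finitely many intervals of monotonicity, and $\alpha'=0$ outside $[-1,1]$. Moreover $\alpha(0)=0$, $\alpha''(0)>0$, and $\alpha(x)>0$ for $x\ne0$.

Secondary throats and different end sections are allowed.

For a polytropic gas, $G=-f+(0,p,0)$. At a sonic state $v=c$, the covector $\ell$ is a positive multiple of $dv-dp/(\rho c)$. This form takes the value $c^2$ on $G$ and $\gamma/\rho$ on $(0,1,0)$. Also $DG\,r_1=(\nabla p\cdot r_1)(0,1,0)\neq0$. Thus **(H1) and (H2) hold for the full Euler equations at every such state.**

By *the solution* we mean the trajectory of the local semigroup of [CG, Theorem 1.2]. It is an entropy solution, obtained by operator splitting, and it can be continued while its total variation stays small. It is uniquely characterized by integral estimates of the type used in [GMS]. On bounded time intervals it depends Lipschitz continuously on the data in $L^1$. By finite propagation speed, the data need not be integrable.

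**Theorem 1.** *Assume (H1)–(H3). For every $M$ there are $\varepsilon_0,C>0$ such that, if $0<\varepsilon<\varepsilon_0$ and*
$$\|u_0\|_\infty+\mathrm{TV}(u_0)\le M\varepsilon,$$
*then the solution of (1.1) exists for all $t\ge0$, and*
$$\sup_{t\ge 0}\big(\|u(t)\|_\infty+\mathrm{TV}\,u(t)\big)\le C\varepsilon,\qquad \int_0^\infty\!\!\int|\alpha'(x)|\,|u_t|\le C. \tag{1.2}$$

Steady transonic flows have variation of order $\varepsilon$, and $M$ is arbitrary. The theorem therefore includes choking, unstable standing shocks, shocks that cross the throat repeatedly, and their interactions.

**Corollary 2.** *Suppose also that $\alpha'\ne0$ a.e. in $(-1,1)$ and that the system has a convex entropy.*

*(i) As $t\to\infty$, $u(t)$ converges in $L^1(-1,1)$ to a steady entropy solution.*

*(ii) Let $u^l$ be the solution with datum $u_0$ and with $a(x)$ replaced by $a(x/l)$. Along a sequence $l\to0$, it converges to a BV entropy solution $u$ of $u_t+f(u)_x=0$ in $x\ne0$. For a.e. $t$, there is a steady entropy solution of (1.1) equal to $u(t,0-)$ for $x<-1$ and to $u(t,0+)$ for $x>1$.*

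Part (ii) is a transonic counterpart of the junction limit of [GMS]. We do not claim that this limit is unique. Monotone ducts, whose narrowest section extends to infinity, are not covered by (H3).

**Idea of the proof.** We estimate $u_t$, which vanishes on all steady flows. It cannot be bounded by a linear stability argument, because standing shocks may be unstable. However, a suitable scalar function of $f(u)$ increases in time across every $k$-shock, whichever way the shock moves. Its variation is therefore controlled by the rarefaction part of $u_t$, which the instability does not feed (§5). This shows that the flow is close to a steady profile, up to a square-summable defect (§6). We can then control the transonic shocks (§7) and the waves radiated into the other families (§8).

## 2. Preliminaries

Normalize $f(0)=0$ and $\ell G(0)=1$. By finite propagation speed we may take $u_0$ constant near $\pm\infty$. By (H3),
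$$C^{-1}\varepsilon^2x^2\le a(x)\le C\varepsilon^2x^2,\qquad |a'(x)|\le C\varepsilon^2|x|\qquad(|x|\le4).$$

Constants $C$ depend only on $f,G,\alpha,M$. We shall use a bootstrap constant $K$, and $C_K$ may also depend on $K$. We take $\varepsilon$ small depending on $K$, and write $o(1)$ for quantities bounded by $C_K\varepsilon$. The intervals $I_n=[n/\varepsilon,(n+1)/\varepsilon]$ are called *windows*.

### Waves

Put $z=\lambda_k(u)$ and $F=f(u)$. Let $\bar\lambda_i(u,u')$ and $\bar r_i(u,u')$ be the eigenvalues and eigenvectors of $\bar A=\int_0^1Df(u+\tau(u'-u))\,d\tau$, normalized by $l_i(0)\bar r_i=1$. Their values at $(u(t,x-),u(t,x+))$ are denoted by $s_i$ and $\hat r_i$. We write $s=s_k$ and
$$\operatorname{div}_i\rho=\partial_t\rho+\partial_x(s_i\rho).$$

For a.e. $t$, every jump of $u(t)$ is a single admissible shock or contact. Indices $L,R$ denote left and right traces. A $k$-shock has strength $\sigma=z_L-z_R>0$ and speed $s=\frac12(z_L+z_R)+O(\sigma^2)$.

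Let $v_i$ be the usual wave measures [B, §10.1]. They equal $l_i(u)u_x$ on the continuous part and the Riemann wave strengths at jumps. Define $w_i$ by $u_t=\sum w_i\hat r_i$. Then
$$w_i=-\theta_is_iv_i+a'G_i,\qquad F_t=\sum s_iw_i\hat r_i,\qquad \theta_i=1+o(1),\quad G_k=1+o(1). \tag{2.1}$$
We write $|w_\perp|=\sum_{j\ne k}|w_j|$, and use the same convention for other vectors. The *rarefaction parts* of $w_k$ are
$$R_r=w_k^-\mathbf 1_{\{s>0\}},\qquad R_l=w_k^+\mathbf 1_{\{s<0\}},\qquad R=R_r+R_l .$$
They do not charge shocks, and the reflection $x\mapsto-x$ exchanges them. By (2.1),
$$R_r\le2|z|v_k^++2(a')^-,\qquad R\le 2|z|v_k^++2|a'|,\qquad |z|v_k^+\le2R+2|a'|. \tag{2.2}$$

The quantities $z$ and $y=F-(\ell F)r_k(0)$ are local coordinates in state space. On a level curve of $y$, the function $\ell f$ has a nondegenerate minimum at $z=0$. Subtracting this minimum value gives a smooth function $\Theta$ with
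$$\Theta(f(u))=\tfrac12z^2(1+O(|u|)),\qquad\nabla\Theta(F)=\ell+O(|F|).$$
Hence
$$\partial_t\Theta(F)=(1+o(1))\,s\,w_k+O(\|u\|_\infty|w_\perp|),\qquad (s\,w_k)^-=|z|R. \tag{2.3}$$

### Superposition

We use the following form of Smirnov's theorem [S]; see also [BB]. Let $\rho\ge0$ be a finite measure on $(t_1,t_2)\times\mathbb R$, let $\lambda$ be bounded, and suppose $m=\partial_t\rho+\partial_x(\lambda\rho)$ is a finite measure. Then
$$\rho=\int (t,\gamma(t))_\#dt\;d\pi(\gamma)$$
for a finite measure $\pi$ on solutions of $\dot\gamma=\lambda(t,\gamma)$ defined on subintervals. Their initial points are distributed as $\rho(t_1+)+m^+$. We say that $\pi$ *represents* $\rho$.

### Approximation

Let
$$Q=\sum_{i<j}(|v_j|\otimes|v_i|)\{x<y\}+\sum_{i\ \text{gen. nonlinear}}(v_i^-\otimes|v_i|)\{x\ne y\}.$$
We recall two facts from [B, §10.1]. First, $Q$ and $v_i^\pm(J)+CQ$ are lower semicontinuous in $L^1$, for any finite union $J$ of open intervals. Second, a small BV function can be approximated by piecewise constant ones so that $v_i^\pm$ and $Q$ converge.

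Call $\mathcal L_0+C_0Q$ *admissible* if $\mathcal L_0$ is a weakly continuous, nondecreasing function of the measures $v_i^\pm$, and is $3$-Lipschitz in the variation norm. For a large fixed $C_0$, admissible functionals are lower semicontinuous. By Glimm's estimates, they do not increase at front interactions.

We approximate $u$ by fractional-step front tracking [AG, CG]. A source step of length $\tau$ changes the wave measures by $O(\varepsilon^2\tau)$ in variation. We also *restart* the scheme from the exact solution at the points of a finer and finer time grid. For each grid, lower semicontinuity lets us choose the accuracy so that the restarts increase a given admissible functional by an arbitrarily small total amount.

Apply this also to $\Upsilon=\sum|v_i|(\mathbb R)+C_0Q$. Since $\Upsilon(u(t))-C\varepsilon^2t$ is nonincreasing, $\Upsilon$ of the approximations converges to $\Upsilon(u(t))$ for a.e. $t$. Lower semicontinuity then forces $v_i^\pm$ and $Q$ to converge, also locally. The states therefore converge uniformly at continuity points, and near a shock a single front carries asymptotically all the strength. Thus *the wave measures, weighted by any continuous function of the speed, converge to those of $u$.*

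**Lemma 3.** *Suppose $\|u(t_1)\|_\infty+\mathrm{TV}\,u(t_1)\le B\varepsilon$ with $B\le K$. Then $u$ exists on $[t_1,t_1+2/\varepsilon]$, where it satisfies the same bound with $C(B+1)$ in place of $B$. On this interval:*

*(a) $\operatorname{div}_iv_i^\pm$ is a finite measure whose positive part has mass at most $C\varepsilon$;*

*(b) $v_k^+(t;[-4,4])\le C\varepsilon$ for $t\ge t_1+1/\varepsilon$.*

*Proof.* The total effect of interactions and source steps is at most $C(K^2\varepsilon^2+\varepsilon)\le C\varepsilon$. This gives the first assertion.

For (a), use the admissible functional $\int\varphi\,dv_i^\pm+C_0Q$, where $0\le\varphi\le1$ is a test function. In the limit we get $-\iint(\varphi_t+s_i\varphi_x)v_i^\pm\le C\varepsilon$.

For (b), we follow the proof of [B, Theorem 10.3]. Let $J\subset[-5,5]$ be a finite union of intervals. In an approximation without restarts, draw backward $k$-characteristics from its endpoints for a time $1/\varepsilon$. No $k$-front crosses them, so the signed strength $m$ of the enclosed $k$-fronts varies by at most $C\varepsilon$.

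The enclosed length has derivative $m$, up to the strength of the other enclosed fronts. The region has width at most $C_K$, so this error integrates to at most $C_K\varepsilon$. Hence $(m(t)-C\varepsilon)/\varepsilon\le 11$. Up to $C_K\varepsilon^2$, $m(t)$ is the increment of $\ell u$ over $J$. The bound therefore passes to the limit, and we take the supremum over $J$. ∎

## 3. Time differences

The computations in this section adapt those of the $L^1$ stability theory [BLY, HL]. On a time interval starting at $t_1$, put $\tilde u(t,x)=u(t+h,x)$ and write
$$d=\frac{\tilde u-u}h=\sum_i q_i\,\bar r_i(u,\tilde u),\qquad X_i^\pm=q_i^\pm(1,\bar\lambda_i),\qquad X_i=X_i^+-X_i^- .$$
Let $J_{im}=(\bar\lambda_i-s_m)q_i$, using left traces at jumps. Let $E_i$ be the measure $\sum_m|J_{im}||v_m|$, plus the same expression formed with the waves of $\tilde u$. The terms coming from $\tilde u$ are estimated by exchanging $u$ and $\tilde u$, and we do not write them out. Set
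$$E=\sum_i\|E_i\|,\qquad D=\iint|a'||d|,\qquad N=\|d(t_1)\|_{L^1}+\sum_{i,\pm}\|\operatorname{div}X_i^\pm\|.$$
These are finite for fixed $h$. An *$m$-wave curve* is a Lipschitz curve with $\dot\gamma=s_m$ which, at a.e. time, lies at a continuity point or at an $m$-jump of $u(t)$.

**Lemma 4.** *(a) Put $e=\sum_mE_m+|a'||d|$ and*
$$\mu^h=C\Big(\sum_{j\neq k}E_j+|a'||q_\perp|+\|u\|_\infty\, e\Big).$$
*Then $|\operatorname{div}X_i|\le Ce$ and $\operatorname{div}X_i^\pm\le Ce$. Moreover*
$$|\operatorname{div}X_k-c_*a'q_k|\le\mu^h,\qquad \operatorname{div}X_k^\pm\le c_*a'q_k^\pm+\mu^h. \tag{3.1}$$
*In particular,*
$$N\le C(\|d(t_1)\|_{L^1}+E+D). \tag{3.2}$$

*(b) Along an $m$-wave curve, let $\iota(t)\,dt$ be the restriction of $\sum_\pm|\operatorname{div}X_m^\pm|$ to the curve. Then*
$$J_{mm}^-\le C\|u\|_\infty\sum_{i\ne m}(|q_i^L|+|q_i^R|)+\iota, \tag{3.3}$$
*and $\iota$ may be omitted where $u$ is continuous. Also $\int_\gamma|J_{im}|\,dt\le CN$ for all $i$.*

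*(c) On the interval of Lemma 3, $N+E+D\le C(B+1)\varepsilon$. The distributions $\operatorname{div}_iw_i^\pm$ are measures obeying the same bound.*

*Proof.* (a) Subtracting the equations for $\tilde u$ and $u$ gives
$$\sum_i\operatorname{div}(\bar r_iX_i)=a'\big(DG(0)+O(\|u\|_\infty)\big)d.$$
We use the BV product rule $\operatorname{div}(gX)=g^R\operatorname{div}X+X^L\cdot Dg$. By (2.1), any smooth function $g(u,\tilde u)$ satisfies $|X_i^L\cdot Dg|\le C(E_i+|a'||q_i|)$. This bounds $|\operatorname{div}X_i|$. Multiplying the equation by $\ell$, and using $\ell\bar r_k=1$ and $\ell\bar r_j=O(\|u\|_\infty)$, gives the first inequality in (3.1).

Off the jump set, $\operatorname{div}X_i^\pm=\pm\mathbf 1_{\{\pm q_i>0\}}\operatorname{div}X_i$. At a jump of speed $\dot x$, checking signs gives $\operatorname{div}X_i^\pm\le|\operatorname{div}X_i|$, unless
$$q_i^Lq_i^R<0\quad\text{and}\quad\bar\lambda_i^L<\dot x<\bar\lambda_i^R.$$
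In this exceptional case the jump belongs to family $i$. That family cannot be genuinely nonlinear, since then $\bar\lambda_i^R<\bar\lambda_i^L$.

If it is linearly degenerate, the equations $q_m=0$ for $m\ne i$ describe the contact curve. Therefore
$$|\bar\lambda_i-\lambda_i(u)|+|\bar\lambda_i-\lambda_i(\tilde u)|\le Ch\sum_{m\ne i}|q_m|. \tag{3.4}$$
Since $q_i$ changes sign, $h|q_i^L|$ is at most a constant times the size of the jump. The left flux $|(\bar\lambda_i^L-\dot x)q_i^L|$ is thus bounded by the density of $Ce$. The right flux differs from it by the density of $\operatorname{div}X_i$. This proves the bounds on $\operatorname{div}X_i^\pm$, and (3.2) follows by integration.

(b) For a linearly degenerate field, (3.3) follows from (3.4). Let the field be genuinely nonlinear. If $u$ and $\tilde u$ do not both jump, then with $q'=q(u_R,\tilde u_L)$,
$$\bar\lambda^L_m-s_m=h\Big(\big(\tfrac12+o(1)\big)q_m'+O\big(\textstyle\sum_{i\ne m}|q_i'|\big)\Big).$$
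Here $q'=q^L$ if $u$ is continuous, and $q'=q^R$ otherwise. This proves (3.3) when $q_m^Lq_m'\ge0$. Whenever $q_m^Lq_m^R<0$, we have $|J_{mm}|\le\iota$ directly.

Suppose finally that both solutions jump and that $q_m^Lq_m^R\ge0$. If $\bar\lambda_m^L\ge s_m\ge\bar\lambda_m^R$, the two fluxes have opposite signs, and again $|J_{mm}|\le\iota$. Otherwise, by the Lax inequalities, on one side $\bar\lambda_m$ does not lie between $\lambda_m(u)$ and $\lambda_m(\tilde u)$. It equals their mean up to $O(|\tilde u-u|^2)$, so $|q_m|\le C\sum_{i\ne m}|q_i|$ on that side. The two fluxes differ by at most $\iota$, and (3.3) follows.

By the Gauss–Green formula, the total flux of $X_i^\pm$ through any Lipschitz curve $x=\gamma(t)$ is $O(N)$, from either side. For $i\ne m$, this flux has constant sign and is comparable to $q_i^\pm$. For $i=m$, use $|J|=J+2J^-$ and (3.3).

(c) By Lemma 3(a), each $|v_m|$ is represented by wave curves of total mass at most $C_K\varepsilon$. Hence $E\le C_K\varepsilon N$, and (3.2) gives the bound.

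As $h\to0$, $X_i^\pm\rightharpoonup w_i^\pm(1,s_i)$. To see this on a line $x=\text{const}$, isolate the large jumps and use the strict convergence of the difference quotients of a BV function. The last assertion follows. ∎

## 4. The bootstrap

Let $T$ be a multiple of $1/\varepsilon$. Let $\pi_\perp$ represent the measures $|w_j|$, $j\ne k$, on $(0,T)$, and let $P$ be its total mass. Put
$$H(t)=\int_0^t\!\!\int_{1<|x|<2}|z|\,v_k^+ .$$
In §§4–8 we assume
$$\|u\|_\infty+\sup_{t\le T}\mathrm{TV}\,u(t)+H(T)+P\le K\varepsilon, \tag{B}$$
and we set $U=\varepsilon+\|u\|_\infty+P$. By Lemma 3,
$$v_k^+(t;[-4,4])\le C\varepsilon,\qquad H'\le CU\varepsilon. \tag{4.1}$$

Fix a smooth even cutoff $\chi(x)$, nondecreasing in $|x|$, equal to $0$ for $|x|\le1$ and to $1$ for $|x|\ge2$.

A *fast curve* is a curve with speed $\lambda_j(0)+o(1)$ for some $j\ne k$. Prolong it with speed $\lambda_j(0)$ to a graph $t=\tau_\gamma(x)$. Its *passage time* $\tau(\gamma)$ is the point of $[0,T]$ nearest to $\tau_\gamma(0)$.

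**Lemma 5.** *The measure $\chi v_k^+$ is represented by curves of total mass at most $C(\varepsilon+H(T))$. For each fast curve $\gamma$ and each $\varrho\le1$,*
$$v_k^+\{|t-\tau_\gamma(x)|<\varrho\}\le C\varrho\,\big(\varepsilon+H(\tau(\gamma))\big). \tag{4.2}$$

*Proof.* We first show that
$$\|(\chi\operatorname{div}_kv_k^+)^+\|\le C_K\varepsilon^2. \tag{4.3}$$
The difficulty is that a slow shock may cross $1<x<2$ arbitrarily often. For $L\in(1,2)$ and a test function $0\le\varphi\le1$, apply to the restriction of $u$ to $x>L$ the functional
$$\mathcal L_L=\beta\sum_iV_i+C_0\Big(Q-V_k^-\sum_{i\le k}V_i\Big)+\int\varphi\,dv_k^+ .$$
Here $V_i$ and $V_k^-$ are the masses of $|v_i|$ and $v_k^-$, and $\beta=C_K\varepsilon$ is large enough to make $\mathcal L_L$ admissible.

Apart from the last term, a $k$-shock entering $x>L$ changes $\mathcal L_L$ by exactly $\beta\sigma-C_0\sigma^2$. Any other front changes it by $O(\beta)$ times its strength.

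Let $\sigma_0(u)$ be the strength of the standing $k$-shock with left state $u$ if $z(u)>0$, and let $\sigma_0(u)=0$ otherwise. This function is Lipschitz, and every $k$-shock satisfies
$$\sigma^2=\sigma_0(u_L)^2-\sigma_0(u_R)^2+O(\sigma|s|).$$
Indeed, if $|s|\le\sigma/4$, then $z_R<0$ and $\sigma-\sigma_0(u_L)=O(s)$. Otherwise $\sigma,z_L,z_R$ are all $O(s)$.

The contribution of shock crossings to $\int_1^2\chi'(L)\mathcal L_L\,dL$ therefore telescopes against $\int_1^2\chi'(\beta z-C_0\sigma_0^2)\,dx$, which is at most $C_K\varepsilon^2$ in size. Passing to the limit in the approximations of §2, we obtain on $x>1$
$$\langle\operatorname{div}_kv_k^+,\chi\varphi\rangle\le C_K\varepsilon^2+C\iint_{1<x<2}\big(\beta|z|v_k^++\beta|w_\perp|+|sw_k|\big).$$
By (2.3), the last term integrates to at most $CU(U+H(T))$. Thus (B) gives (4.3), the side $x<-1$ being symmetric.

The curves representing $\chi v_k^+$ now consist of a family of mass at most $C\varepsilon$, together with curves born in $1<|x|<2$. Those born there before time $t$ have mass at most $CH(t)$. Each curve spends time at most $C\varrho$ in the strip in (4.2). Those born in $1<|x|<2$ after time $\tau(\gamma)+C$ miss it, and $H(\tau(\gamma)+C)\le H(\tau(\gamma))+\varepsilon$ by (4.1).

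The part of the strip in $|x|\le2$ lies in a time interval of length $C$. Represent $v_k^+$ on that interval. By (4.1) and Lemma 3(a), the curves meeting $|x|\le2$ have mass at most $C\varepsilon$. This proves (4.2). ∎

Now use §3 on $(0,T-h)$. By Lemma 4(c), we can fix a sequence $h\to0$ along which $N+E+D$ has a finite limit $Y$. Note that $P\le CY$. Put $c_1=\frac12\min_{j\ne k}|\lambda_j(0)|$ and
$$\Omega_t=\{(t',x):0\le t'<T,\ \ t'<t+1+(4-|x|)/c_1\},\qquad 0\le t\le\infty.$$

**Lemma 6.** *There are measures $\mu\ge0$ on $[0,T)\times\mathbb R$ and $\nu\ge0$ on $[0,T]$, with $\|\nu\|\le CY$, such that*
$$|\operatorname{div}_kw_k-c_*a'w_k|\le\mu,\qquad\operatorname{div}_kw_k^\pm\le c_*a'w_k^\pm+\mu, \tag{4.4}$$
*where $w_k$ is extended by zero to $t<0$. They satisfy $\mu(\Omega_t)\le C\mathcal M(t)$, where*
$$\mathcal M(t)=U^2+UY+\int_{\{\tau\le t+C\}}H(\tau)\,d\nu(\tau). \tag{4.5}$$
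*Moreover*
$$\sum_{j\ne k}\|E_j\|\le C_K\varepsilon N,\qquad\mathcal M(\infty)\le C_K\varepsilon(\varepsilon+Y). \tag{4.6}$$

*Proof.* For $m\ne k$ we have $|v_m|\le C|w_m|+C|a'|$. Lemma 4(b) gives
$$\sum_{m\ne k}\iint|J_{im}||v_m|\le CPN+C\iint|a'||q_i|. \tag{4.7}$$
For $i\neq k$, the flux bound on vertical lines gives $\iint_{|x|<3}|q_i|\le CN$.

Next,
$$X_i^\pm\cdot Dz=q_i^\pm(\bar\lambda_i-s)v_k+O\Big(\sum_{m\ne k}|J_{im}||v_m|+|a'||q_i|\Big).$$
Integrate the product rule for $zX_i^\pm$ over $\Omega_t$, whose sides are noncharacteristic. This yields
$$\Big|\iint_{\Omega_t}q_i^\pm(\bar\lambda_i-s)v_k\Big|\le CUN+C\iint|a'||q_i|. \tag{4.8}$$

Let $j\ne k$. Since $|v_k|=2v_k^+-v_k$, it remains to bound $\iint_{\Omega_t}|q_j|v_k^+$. Represent $|q_j|$ by fast curves of total mass at most $CN$. Let $\nu^h$ be the distribution of their passage times, summed over $j$. A fast curve meeting $\Omega_t$ has passage time at most $t+C$. Approximate the trace of $|q_j|$ by one-sided averages, and use Fatou's lemma and (4.2). We get
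$$E_j(\Omega_t)\le CUN+C\int_{\{\tau\le t+C\}}H\,d\nu^h .$$

Since $\nabla(\ell f)=O(|u|)$, we also have
$$\|q_k(0)\|_{L^1}\le\|\ell d(0)\|_{L^1}+CU\|d(0)\|_{L^1}\le CU^2.$$
Let $\mu$ be a weak limit of $\mu^h+|q_k(0)|\delta_{t=0}$. Let $\nu$ be a weak limit of $\nu^h$, plus the distribution of passage times under $\pi_\perp$. All the assertions now follow from (3.1) and (B). ∎

## 5. The rarefaction part

Let $\gamma$ be a $k$-wave curve which, at a.e. time, is at a continuity point or on a shock of *negative* speed. The curves representing $w_k^-$ are of this kind. Put
$$p(t)=z(t,\gamma(t)+)^+,$$
so that $p=\dot\gamma^+$ a.e. Let $\kappa(I)$ be the $\pi_\perp$-measure of the curves whose closed graphs meet $\gamma$ at a time in $I$. A fast curve meets $\gamma$ at most once, so $\|\kappa\|\le P$.

**Lemma 7.** *The function $p$ has bounded variation. Its upward jumps at $t$, including one at the initial time, are at most $C\kappa(\{t\})$. Call the components of the open set $\{t:p(t-)>0,\ p(t+)>0\}$* episodes. *On each episode,*
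$$|dp-a'(\gamma)\,dt|\le o(1)|a'(\gamma)|\,dt+C\kappa. \tag{5.1}$$
*Furthermore $U\le C(\varepsilon+P)$.*

*Proof.* We use Dafermos' thin-strip argument [D]. Let $\psi'(\xi)$ be either $e^{L\xi}\mathbf 1_{\{\xi>0\}}$ or $-e^{-L\xi}$, with $L$ a large constant, and let $\Psi'=\xi\psi'$. Then
$$\psi(z)_t+\Psi(z)_x\le(1+o(1))\psi'(z)a'+C|w_\perp|. \tag{5.2}$$
Off the $k$-shocks this follows from (2.1).

At a $k$-shock, the left side has density $-\int_{z_R}^{z_L}(\xi-s)\psi'\,d\xi$, which is nonpositive. Indeed, the weight $e^{\pm L\xi}$ moves the mean of $[z_R,z_L]$ by about $\pm L\sigma^2/12$, while $s$ is within $O(\sigma^2)$ of the midpoint. Truncation to $\xi>0$ only increases the mean.

For the first $\psi$, average (5.2) over $\gamma<x<\gamma+\varrho$. The function $\xi\mapsto\Psi(\xi)-\dot\gamma\psi(\xi)$ is minimal at $\xi=z(t,\gamma+)$, because either this number equals $\dot\gamma$ or both are negative. So the lateral fluxes have the favourable sign. As $\varrho\to0$, the last term of (5.2) contributes at most $C\kappa([t_1,t_2])$ over $[t_1,t_2]$. This gives the BV bound, the bound on upward jumps, and the upper bound in (5.1).

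During an episode, $\gamma$ is at a continuity point for a.e. $t$. The second $\psi$, averaged over $\gamma-\varrho<x<\gamma$, then gives the lower bound in (5.1).

From every point there is a shock-free backward $k$-characteristic [D, §10.3]. On a time interval where $p\ge\varepsilon$, it moves monotonically and $\int|a'|\,dt\le C\varepsilon$. Hence $z\le C(\varepsilon+P)$, and by reflection $|z|\le C(\varepsilon+P)$. Finally, $|u|\le C(|z|+|F|)$ and $\mathrm{TV}\,F(t)\le CP+C_K\varepsilon^2$, while $u(t,-\infty)=u_0(-\infty)$. This bounds $U$. ∎

Fix $t\le\infty$ and write $\mathcal M=\mathcal M(t)$. Represent $w_k^-$ by a measure $\pi$. Keep only the curves born in $\Omega_t$, and stop them when they leave it; no $k$-wave curve enters $\Omega_t$. Let $\Pi$ be the measure on episodes obtained by summing over the episodes of each curve. It represents $R_r$ in $\Omega_t$.

Fix a finite partition of $[-4,4]$ into intervals $[x_i,x_{i+1}]$ on which $a$ is monotone. On the intervals where $a$ is nonincreasing, put
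$$\zeta(x)^2=\tfrac12\min\{a(x_i)-a(x),\ a(x)-a(x_{i+1})\},$$
and put $\zeta=0$ elsewhere. Then $\zeta^2\le a/2$ and $\int(a')^-/\zeta\,dx\le C\varepsilon$. An episode is *full* if $p>\zeta(\gamma)$ on a set of times of positive measure.

**Lemma 8.** *With $p$ taken right-continuous,*
$$\Pi(\text{full episodes})+\int\!\!\int_e\frac{d\kappa}{\zeta+p}\,d\Pi(e)+\iint_{\Omega_t\cap\{z\le\zeta\}}\frac{|a'|}{\zeta}R_r\le C\mathcal M. \tag{5.3}$$

*Proof.* For $0<\beta<\varepsilon$ let $\zeta_\beta=(\zeta^2+\beta^2)^{1/2}$. Along an episode $e=(t_0,t_1)$, put
$$\phi=\min(1,p/\zeta_\beta),\qquad\omega=1/(\zeta_\beta+p).$$
Define the cost of the episode by
$$W_e=\mathbf 1_e+\int_{[t_0,t_1)}\omega(t'+)\,d\kappa+\frac1\beta\int_e(a')^+\mathbf 1_{\{p<\beta\}}\,dt'.$$
Here $\mathbf 1_e=1$ if the curve is born at time $t_0$ with $z(t_0,\gamma(t_0)+)>0$, and $\mathbf 1_e=0$ otherwise.

We have $|\zeta_\beta'|\le|a'|/(4\zeta_\beta)$. So, where $a'<0$ and $p<\zeta_\beta$, the drift in (5.1) decreases $\phi$ at a rate at least $|a'|/(4\zeta_\beta)$. An upward jump $\Delta p$ increases $\phi$ by at most $C\omega(t'+)\Delta p$. Lemma 7 therefore gives
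$$\sup_e\phi+\int_e\frac{(a')^-}{\zeta_\beta}\mathbf 1_{\{p<\zeta_\beta\}}\,dt'\le CW_e. \tag{5.4}$$
An episode crosses each interval of the partition at most once. By (5.1) and (5.4),
$$\int_e|a'|\,dt'\le C\big(\sup_e p+\kappa(e)\big)\le C_K\varepsilon W_e. \tag{5.5}$$

We now integrate the three terms of $W_e$ with respect to $\Pi$.

*Births.* By (4.4), the initial points have distribution at most $\mu+C|a'|w_k^-$. On the shocks charged by $w_k^-$ we have $z_R<s<0$, so mass created on those shocks by the term $|a'|w_k^-$ is not counted. By (5.5), the first term therefore contributes at most
$$\mu(\Omega_t)+C\iint_{\Omega_t}|a'|R_r\le C\mathcal M+C_K\varepsilon\int W_e\,d\Pi.$$

*Fast waves.* Fix a fast curve $\gamma'$ meeting $\Omega_t$. A $k$-wave curve that meets $\gamma'$ at time $t'$, and continues, then spends a time comparable to $\varrho$ in the strip $S_\varrho=\{0<t''-\tau_{\gamma'}(x)<\varrho\}$. Set $\omega=0$ off the episodes. Fatou's lemma, (2.2) and (4.2) give
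$$\int\omega(t'+)\,d\pi\le\liminf_{\varrho\to0}\frac C\varrho\iint_{S_\varrho}\frac{R_r}{\zeta_\beta+z}\le\liminf_{\varrho\to0}\frac C\varrho\iint_{S_\varrho}\Big(v_k^++\frac{(a')^-}{\zeta}\Big)\le C\big(\varepsilon+H(\tau(\gamma'))\big).$$
Integrating in $\gamma'$ with respect to $\pi_\perp$ bounds the second term by $C\mathcal M$.

*Passage through the sonic state.* Where $a'>0$, (2.2) gives $R_r\le2zv_k^+$. The third term thus contributes at most $2\iint_{\{0<z<\beta\}}|a'|v_k^+$, which tends to $0$ with $\beta$.

Absorbing the term $C_K\varepsilon\int W_e\,d\Pi$, we get $\limsup_{\beta\to0}\int W_e\,d\Pi\le C\mathcal M$. Now (5.3) follows from (5.4) and Fatou's lemma. ∎

By reflection, the same statements hold for $R_l$. From now on $\Pi$ includes the episodes of both directions.

**Lemma 9.** *On the time interval $(0,\min(t,T))$, the slice of $|sw_k|$ at a.e. $x\in(-3,3)$ has mass at most $C\mathcal M$. Moreover*
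$$\mathrm{TV}\,\Theta(F(\cdot,0))+U\,\mathrm{TV}\,F(\cdot,0)\le C\mathcal M.$$

*Proof.* Fix $x_0\in(-3,3)$ and add it to the partition. The slice of $|z|R$ at $x$ is the $\Pi$-measure of the episodes crossing $x$. Full episodes contribute at most $C\mathcal M$.

By (5.3), the remaining contribution $g(x)$ from either direction satisfies $\int|a'|\zeta^{-2}g\,dx<\infty$. Just to the right of $x_0$, either $\zeta=0$ and $g=0$, or $\zeta^2=\frac12|a-a(x_0)|$ and $\int|a'|\zeta^{-2}dx$ diverges. In both cases $\operatorname{ess\,liminf}_{x\downarrow x_0}g=0$. At most one direction has $\zeta\neq0$ there.

By (2.3), the negative variation of $\Theta(F(\cdot,x))$ is thus at most $C\mathcal M$ along a sequence $x\downarrow x_0$. Since $0\le\Theta(F)\le CU^2$, the same holds for its total variation.

The map $x\mapsto F(\cdot,x)$ is continuous in $L^1$, because $F_x=a'G-u_t$ does not charge vertical lines. Hence $\mathrm{TV}\,\Theta(F(\cdot,x_0))\le C\mathcal M$ for every $x_0$. The remaining claims follow from (2.1), (2.3) and lower semicontinuity. ∎

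## 6. The flow is close to a steady profile

**Proposition 10.** *Let $t_*\le T$ be a positive multiple of $1/\varepsilon$. There are Lipschitz functions $r>0$ and $z_0\ge0$ on $[0,t_*]$ with*
$$|\dot r|+|\dot z_0|\le C\varepsilon r,\qquad\varepsilon\int_0^{t_*}r^2\,dt\le C\mathcal M(t_*),$$
*which have the following properties. Put $Z=(z_0(t)^2+2a(x))^{1/2}$ and $\hat Z=\max(Z,r)$. For a.e. $t$ and all $|x|<3$:*

*(a) $\big||z|-Z\big|\le\hat Z/20$, and jumps of the families $j\ne k$ change $z$ by at most $r$;*

*(b) on the set $\{t'\le t_*,\ |t'-t|\le2/\varepsilon,\ |x'|\le|x|\}$, we have $\operatorname{osc}u\le C\hat Z(t,x)$ and $\operatorname{osc}\ell F\le C\hat Z(t,x)^2$.*

*Proof.* Write $\mathcal M=\mathcal M(t_*)$ and $\Phi=\Theta(F)-a$, so that $\Phi\ge-a$. For a small constant $\theta$, to be fixed later, let
$$\mathcal O=\{|x|<3,\ \ \Phi\ge-a/2,\ \ |\Phi|\ge\theta a\}.$$

**Step 1: rarefactions visit $\mathcal O$ in few windows.** Let $b_n$ be the $\Pi$-measure of the episodes that spend positive time in $\mathcal O$ during $I_n$. We claim that $\sum b_n\le C_\theta\mathcal M$.

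In $\mathcal O$ we have $p^2>a/2$ and $|p^2/2-a|\ge\theta a/2$. In particular these episodes are full. Cut such an episode into at most $1+\eta^{-1}\int_e d\kappa/(\zeta+p)$ open arcs, on each of which this integral is at most a small number $\eta=\eta(\theta)$. Cut it also at $x=0$. By Lemma 8, it suffices to show that each arc visits $\mathcal O$ in at most $C_\theta$ windows.

At a visit, $p\ge\varepsilon|\gamma|/C$. By (5.1), $p$ stays comparable to this value for a further time $1/(C\varepsilon)$, unless the arc ends. During that time $\gamma$ moves a distance at least $|\gamma|/C$. Since $\gamma$ is monotone, each dyadic range of $|x|$ accounts for a bounded number of windows.

Choose a visit at a point $x^*$ such that $|x^*|$ is at least half the supremum of $|x|$ over all visits. Let $e^*$ be the value of $p^2/2-a$ there. Consider the part of the arc between $x^*$ and $0$, and let $\bar p$ be the supremum of $p+\varepsilon|\gamma|$ on it. By (5.1),
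$$\operatorname{osc}(p^2/2-a)\le(o(1)+C\eta)\bar p^2 .$$
Hence $\bar p^2\le C(|e^*|+a(x^*))\le C|e^*|/\theta$. For small $\eta$, it follows that $p^2/2-a$ stays between $e^*/2$ and $2e^*$ on this part.

If $e^*>0$, then $p\ge\varepsilon|x^*|/C_\theta$, so this part lasts a time at most $C_\theta/\varepsilon$. If $e^*<0$, then $a\ge|e^*|/2$, so $|\gamma|\ge|x^*|/C_\theta$ and only boundedly many dyadic ranges occur. The claim follows.

**Step 2: notation and oscillation bounds.** Let $\delta_n$ be the $\pi_\perp$-measure of the curves meeting $I_n\times[-3,3]$. Then $\sum\delta_n\le2P$. Set
$$m_n=b_n+U\delta_n+\mathrm{TV}_{I_n}\Theta(F(\cdot,0))+U\,\mathrm{TV}_{I_n}F(\cdot,0),$$
and add $U^2$ for the first and last windows. By Step 1 and Lemma 9, $\sum m_n\le C_\theta\mathcal M$.

Fix $x$, and write $a=a(x)$. Let $\Phi_n\ge0$ be a value of $\Phi(\cdot,0)$ on $I_n$. Let $S_n$ be the essential supremum of $z^2$ on $I_n\times[-|x|,|x|]$. For an integer $\Lambda\ge3$, put
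$$\bar m_n=\sum_{|i-n|\le\Lambda}m_i,\qquad\bar S_n=\max_{|i-n|\le\Lambda}S_i.$$

Project $u$ onto $\{z=0\}$ along the integral curves of $r_k$. This changes $F$ by $O(z^2)$. At a fixed time, the variation of the projected state is at most $C|v_\perp|+C\sum\sigma^3$. Hence
$$|F(t,x')-F(t,0)|\le C(\delta_n+a+S_n)\qquad(t\in I_n,\ |x'|\le|x|).$$
Consequently, on the box formed by the windows $|i-n|\le\Lambda$ and the interval $|x'|\le|x|$,
$$\begin{aligned}\operatorname{osc}(\ell F-\Theta(F))&\le C\bar m_n+o(1)(a+\bar S_n),\\ (\operatorname{osc}u)^2+\operatorname{osc}\ell F&\le C(\bar m_n+a+\bar S_n).\end{aligned} \tag{6.1}$$

**Step 3: from time averages to pointwise bounds.** Integrate the $\ell$-component of (1.1) from $0$ to $x$, and average over $\Lambda$ consecutive windows of the box. The source gives $(1+o(1))a$. The time derivative gives at most $\varepsilon|x|\operatorname{osc}u/\Lambda$. Choosing $\Lambda\ge C/\theta$ and using (6.1), we find
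$$|\text{average of }\Phi(\cdot,x)-\Phi_n|\le e_n:=C\bar m_n+\theta(a+\bar S_n). \tag{6.2}$$

Let $\Phi^\flat=\max(\Phi,-a/2)$ and
$$\Xi=\int_0^\Phi\mathbf 1_{\{\xi\ge-a/2,\ |\xi|\ge\theta a\}}\,d\xi.$$
Then $|\Xi-\Phi^\flat|\le\theta a$. By (2.3),
$$\partial_t\Xi\ge-C\mathbf 1_{\mathcal O}|z|R-CU|w_\perp|.$$
For a.e. $x$, the right side has mass at most $Cm_i$ on $I_i$. Thus, within the box, $\Phi^\flat(\cdot,x)$ never decreases by more than $2e_n$.

Comparison with the average over the $\Lambda$ windows before $I_n$ gives $\Phi^\flat\ge\Phi_n-3e_n$ on $I_n\cup\dots\cup I_{n+\Lambda}$. If $\Phi<-a/2$ at such a time, this forces $a/2\le3e_n$. So in all cases $\Phi^\flat-\Phi\le3e_n$ on these windows. Comparing also with the average over the $\Lambda$ windows after $I_n$, we obtain
$$|\Phi-\Phi_n|\le6e_n\quad\text{on }I_n. \tag{6.3}$$
Within $\Lambda$ windows of $0$ or $t_*$, this inequality is trivial, because $\bar m_n\ge U^2$.

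**Step 4: conclusion.** By (6.3),
$$S_n\le C(\Phi_n+a+\bar m_n)+C\theta\bar S_n,$$
with $C$ independent of $\theta$. Take $C\theta\le1/4$ and iterate, using $|\Phi_{n+1}-\Phi_n|\le m_n+m_{n+1}$. This gives
$$\bar S_n\le C(\Phi_n+a+r_n^2),\qquad r_n^2:=\sum_i2^{-|i-n|/\Lambda}m_i .$$
Hence, on $I_n$,
$$|z^2/2-\Phi_n-a|\le C\theta(\Phi_n+a)+Cr_n^2.$$
Also $r_{n\pm1}\le2r_n$, $\delta_n\le r_n$, and $\sum r_n^2\le C_\theta\mathcal M$.

Fix $\theta$ small. Let $z_0$ interpolate the values $\sqrt{2\Phi_n}$ linearly, and let $r$ interpolate a large constant multiple of the values $r_n$. Then (a) holds, and (b) follows from (6.1). ∎

In §§7–8 we take $t_*=T$ and $\mathcal M=\mathcal M(\infty)$. Note that $|a'|\le C\varepsilon Z$, $|Z_x|\le C\varepsilon$ and $|Z_t|\le C\varepsilon r$.

## 7. Transonic shocks

**Proposition 11.** $\displaystyle D\le\int_0^T\!\!\int|a'||u_t|\le C\mathcal M.$

*Proof.* The first inequality is immediate. The families $j\ne k$ contribute at most $C\varepsilon^2P$, so we consider $w_k$.

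In the region $\{Z>r,\ |x|<3\}$, Proposition 10(a) shows that $z(t,\cdot)$ changes sign only from $+$ to $-$, across a $k$-shock of speed $|s|\le Z/10$. These shocks form a set $\mathcal S$ of disjoint Lipschitz arcs $x=\xi(t)$. At each time, $\mathcal S$ has at most one point in each component of the region, hence boundedly many points. The other $k$-waves in the region have $|s|\ge0.95Z$.

On $\{Z\le3r\}$ we have $|a'|\le C\varepsilon r$, and $|w_k(t)|$ has mass at most $C_K\varepsilon r$ there. On $\{Z>3r\}\setminus\mathcal S$ we have $|a'|\le C\varepsilon|s|$. Proposition 10 and Lemma 9 therefore give
$$\iint_{\{Z\le3r\}\cup\mathcal S^c}|a'||w_k|\le C_K\varepsilon\mathcal M. \tag{7.1}$$

It remains to treat $\mathcal S$. Let $\varphi_0=\eta(Z/r)(1-\chi)$, where $\eta$ is smooth and monotone, vanishes on $[0,2]$, and equals $1$ on $[3,\infty)$. For small $\varrho$, define
$$\varphi=\varphi_0\,(1-|x-\xi(t)|/\varrho)^+$$
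near each arc, and $\varphi=0$ elsewhere. The $k$-waves approach each arc from both sides. So, along the curves representing $w_k^\pm$,
$$\frac{d\varphi}{dt}=A_\varrho+O\big(\varepsilon\mathbf 1_{\{Z\le3r\}}+|s|\big)\mathbf 1_{\{|x-\xi|<\varrho\}},\qquad A_\varrho:=\frac{\varphi_0}{\varrho}|s-\dot\xi|\,\mathbf 1_{\{0<|x-\xi|<\varrho\}}.$$
The atom $W(t)$ of $w_k(t)$ on an arc is $O(Z^2)$. As $\varrho\to0$, the integral of the error term against $|w_k|$ is therefore at most
$$C\varepsilon\int r^2dt+C\iint_{|x|<3}|sw_k|\le C\mathcal M.$$

Test the second inequality in (4.4) with $1-\varphi$, and use (7.1). This bounds the total mass absorbed by the arcs:
$$\limsup_{\varrho\to0}\iint A_\varrho|w_k|\le C\mathcal M .$$
Now multiply the first relation in (4.4) by $\varphi$ and let $\varrho\to0$. On each arc, $y=\varphi_0W$ is then a BV function. The measures
$$dy-c_*a'(\xi)\,y\,dt$$
have total variation at most $C\mathcal M$, summed over all arcs. By the chain rule, the same holds with $|y|$ in place of $y$.

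Multiply the relation for $|y|$ by $\vartheta(\xi(t))$, where $\vartheta$ is smooth with $|\vartheta|\le1$ and $\int|\vartheta'|\le C$. Integration by parts and Lemma 9 give
$$\Big|c_*\sum_{\text{arcs}}\int\vartheta\,a'\,|y|\,dt\Big|\le C\mathcal M+CU^2+\iint_{|x|<3}|\vartheta'||sw_k|\le C\mathcal M.$$
Since $a'$ changes sign finitely often, we can let $\vartheta a'\to|a'|$. As $c_*\ne0$, this and (7.1) prove the proposition. ∎

The sign of $c_*a'$, which decides whether a standing shock is stable, plays no role in this proof.

## 8. Self-interaction of the resonant family

**Proposition 12.** $E\le C_K\varepsilon(N+\mathcal M)+C_KD$.

*Proof.* By (4.6) and (4.7), only $\iint|J||v_k|$ remains to be estimated, where $J=J_{kk}$. Write
$$|J||v_k|=2Jv_k^+-Jv_k+2J^-|v_k|.$$
The integral of the second term is bounded by (4.8). For the third, use (3.3), (4.6), the bound $\sigma\le CU$, and the jump relation for $X_j$, which controls $q_j^R$ by $q_j^L$ and $\operatorname{div}X_j$. Its integral is at most $C_K\varepsilon N$. By Lemmas 4(b) and 5, the same bound holds for $\iint\chi|J|v_k^+$. We are left with $\iint_{|x|\le2}|J|v_k^+$.

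A *piece* is a shock-free $k$-wave curve contained in one window and in $|x|<3$. Along a piece, $|\dot\gamma|\le2\hat Z$, so $\hat Z$ and $r$ vary only by bounded factors.

Let $F^h(t,x)=\frac1h\int_0^h\ell F(t+\tau,x)\,d\tau$. Along a piece,
$$\frac d{dt}F^h(t,\gamma)=\ell(\bar A-z)d+O(|a'||z|)=J+O(U|q_\perp|+|a'||z|).$$
By (3.3), $J^-\le CU|q_\perp|$ there. Proposition 10(b) therefore gives
$$\int_\gamma|J|\,dt\le C\hat Z^2+CU\int_\gamma|q_\perp|\,dt. \tag{8.1}$$
Choose $C_1$ so that every piece meeting $\{Z>C_1r\}$ lies in $\{Z>r\}$.

*The region $Z\le C_1r$.* In each window, represent $v_k^+$ by curves of total mass at most $C_K\varepsilon$, using Lemma 3(a). The part of each curve in $|x|\le2$ is covered by at most $C_K$ disjoint pieces. By (8.1) and (4.6), this region contributes at most
$$C_K\varepsilon\cdot\varepsilon\int r^2dt+CU\iint|q_\perp|v_k^+\le C_K\varepsilon(\mathcal M+N).$$

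*The region $Z>C_1r$.* Here $v_k^+\le C(R+|a'|)/Z$ by (2.2). Proposition 10(b) gives $|J|\le CZ|q_k|$, so the term $|a'|/Z$ contributes at most $CD$.

The measure $R$ in this region is carried by full episodes. Cut each of them into pieces at the ends of the windows and at $|x|=3$. Keep the pieces that meet the region, and divide (8.1) by $\hat Z$. Since $R/\hat Z\le C(v_k^++\varepsilon)$, the terms containing $q_\perp$ total at most $C_K\varepsilon N$.

A retained piece that spans a whole window satisfies $\hat Z\le C\varepsilon\int|\dot\gamma|\,dt$. An episode is monotone, so it has length at most $6$ in $|x|<3$, and at most two of its pieces do not span a whole window. The sum of the values $\hat Z$ over its retained pieces is therefore at most $C_K\varepsilon$. By Lemma 8, the total contribution of these terms is at most $C_K\varepsilon\mathcal M$. ∎

## 9. Proof of the main results

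**Proof of Theorem 1.** Assume (B). We show that it holds with a constant independent of $K$.

We have $\|d(0)\|_{L^1}\le C\varepsilon$. By (3.2), Propositions 11 and 12, and (4.6),
$$Y\le C\varepsilon+C_K\big(\varepsilon Y+\mathcal M(\infty)\big)\le C\varepsilon+C_K\varepsilon(\varepsilon+Y).$$
Thus $Y\le C\varepsilon$. It follows that $P$ and $\|\nu\|$ are at most $C\varepsilon$, and by Lemma 7 so is $U$. By (4.1), $H$ increases by at most $C\varepsilon$ per window.

Next apply Proposition 10 with any multiple $t_*\le T$ of $1/\varepsilon$. On $1<|x|<2$ we have $Z\ge c\varepsilon$ for some $c>0$. When $r<c\varepsilon$, this gives $|z|v_k^+\le C|sw_k|/\varepsilon$ there. The remaining times have measure at most $C\mathcal M(t_*)/\varepsilon^3$, and $H'\le C\varepsilon^2$. Lemma 9 therefore yields
$$H(t_*)\le\frac{C\mathcal M(t_*)}\varepsilon\le C\varepsilon+\frac C\varepsilon\int_{\{\tau\le t_*+C\}}H\,d\nu .$$
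With $H_n=H(n/\varepsilon)$, this implies
$$H_{n+1}\le C\varepsilon+C\sum_{m\le n}\frac{\nu(I_m\cup I_{m+1})}{\varepsilon}\,H_m .$$
The coefficients have bounded sum. The discrete Gronwall inequality gives $H(T)\le C\varepsilon$.

By Lemma 5 and (4.1), $v_k^+(t;\mathbb R)\le C\varepsilon$ for a.e. $t$. Also $|v_\perp|(t;\mathbb R)\le C(P+\varepsilon^2)$. Since $z_x=v_k+O(|v_\perp|)$ and $|z|\le C\varepsilon$, we get $v_k^-(t;\mathbb R)\le C\varepsilon$. Hence $\mathrm{TV}\,u(t)\le C\varepsilon$, and by lower semicontinuity this holds for all $t\le T$.

So (B) holds on $[0,T]$ with a constant independent of $K$. By Lemma 3, Lemma 4(c) and (4.1), the solution extends to $T+1/\varepsilon$ and satisfies (B) there with a constant $C'$, again independent of $K$. The same lemmas give (B) for $T=1/\varepsilon$, after enlarging $C'$ if necessary.

Choose $K=C'$, and then $\varepsilon_0$ small. Induction gives global existence and the first bound in (1.2). The second follows from Proposition 11, since $\mathcal M(\infty)\le C\varepsilon^2$ uniformly in $T$. ∎

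**Proof of Corollary 2.** (i) By (1.2), $u(\cdot,x)$ has bounded variation on $(0,\infty)$ for a.e. $x\in(-1,1)$. Dominated convergence gives a limit in $L^1(-1,1)$. Passing to the limit in the time translates of $u$ shows that it is a steady entropy solution.

(ii) The hypotheses on $u_0$ are invariant under dilations, so Theorem 1 applies after rescaling. The functions $u^l$ have uniformly bounded variation and are uniformly Lipschitz in time with values in $L^1_{\rm loc}$.

By (1.2), the functions $\mathcal U^l(t,y)=u^l(t,ly)$ are bounded in $BV_{\rm loc}$ on $\{\alpha'\ne0\}$. Along a sequence, therefore, $u^l\to u$ and $\mathcal U^l\to\mathcal U$ in $L^1_{\rm loc}$, the latter for $|y|\le1$. Since
$$l\,\mathcal U^l_t+f(\mathcal U^l)_y=a'(y)G(\mathcal U^l),$$
$\mathcal U(t,\cdot)$ is a steady entropy solution on $(-1,1)$ for a.e. $t$.

Integrate the equation for $u^l$ between $ly$ and $x>0$ against a nonnegative test function of $t$. The time derivative and the source contribute $O(x+l)+O(1-y)$. Let $l\to0$, and then $x\downarrow0$ and $y\uparrow1$. This gives $f(u(t,0+))=f(\mathcal U(t,1-))$ for a.e. $t$. The same argument applied to the entropy inequality shows that the entropy flux does not increase from $\mathcal U(t,1-)$ to $u(t,0+)$. The left end is symmetric. Hence $\mathcal U(t,\cdot)$, extended by the constants $u(t,0\pm)$, is a steady entropy solution on $\mathbb R$. ∎

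## References

[AG] D. Amadori, G. Guerra, Uniqueness and continuous dependence for systems of balance laws with dissipation, *Nonlinear Anal.* 49 (2002).

[AGG] D. Amadori, L. Gosse, G. Guerra, Global BV entropy solutions and uniqueness for hyperbolic systems of balance laws, *Arch. Ration. Mech. Anal.* 162 (2002).

[B] A. Bressan, *Hyperbolic Systems of Conservation Laws*, Oxford University Press, 2000.

[BB] S. Bianchini, P. Bonicatto, A uniqueness result for the decomposition of vector fields in $\mathbb R^d$, *Invent. Math.* 220 (2020).

[BLY] A. Bressan, T.-P. Liu, T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, *Arch. Ration. Mech. Anal.* 149 (1999).

[CG] R. M. Colombo, G. Guerra, Hyperbolic balance laws with a non local source, *Comm. Partial Differential Equations* 32 (2007); arXiv:0704.2031.

[CHHQ] S.-W. Chou, J. M. Hong, B.-C. Huang, R. Quita, Global transonic solutions to combined Fanno Rayleigh flows through variable nozzles, arXiv:1611.10083.

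[CS] G.-Q. Chen, M. Schrecker, Vanishing viscosity approach to the compressible Euler equations for transonic nozzle and spherically symmetric flows, arXiv:1711.03626.

[D] C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed., Springer, 2016.

[GL] P. Goatin, P. G. LeFloch, The Riemann problem for a class of resonant hyperbolic systems of balance laws, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 21 (2004).

[GMS] G. Guerra, F. Marcellini, V. Schleper, Balance laws with integrable unbounded sources, arXiv:0809.2664.

[HL] J. Hu, P. G. LeFloch, $L^1$ continuous dependence property for systems of conservation laws, *Arch. Ration. Mech. Anal.* 151 (2000).

[HT] J. Hong, B. Temple, A bound on the total variation of the conserved quantities for solutions of a general resonant nonlinear balance law, *SIAM J. Appl. Math.* 64 (2004).

[HY] S.-Y. Ha, T. Yang, $L^1$ stability for systems of hyperbolic conservation laws with a resonant moving source, *SIAM J. Math. Anal.* 34 (2003).

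[IT] E. Isaacson, B. Temple, Convergence of the $2\times2$ Godunov method for a general resonant nonlinear balance law, *SIAM J. Appl. Math.* 55 (1995).

[L1] T.-P. Liu, Quasilinear hyperbolic systems, *Comm. Math. Phys.* 68 (1979).

[L2] T.-P. Liu, Nonlinear stability and instability of transonic flows through a nozzle, *Comm. Math. Phys.* 83 (1982).

[L3] T.-P. Liu, Nonlinear resonance for quasilinear hyperbolic equation, *J. Math. Phys.* 28 (1987).

[Li] W.-C. Lien, Hyperbolic conservation laws with a moving source, *Comm. Pure Appl. Math.* 52 (1999).

[OS] M. Ohnawa, M. Suzuki, Asymptotic stability of transonic steady nozzle flows, arXiv:2610.33951.

[RXX] J. Rauch, C. Xie, Z. Xin, Global stability of steady transonic Euler shocks in quasi-one-dimensional nozzles, arXiv:1107.5856.

[S] S. K. Smirnov, Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows, *St. Petersburg Math. J.* 5 (1994).

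[T] N. Tsuge, Existence of global solutions for unsteady isentropic gas flow in a Laval nozzle, *Arch. Ration. Mech. Anal.* 205 (2012).
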